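\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Hyperbolization of three-dimensional expanding solitons]{Tameness and hyperbolization of three-dimensional expanding gradient Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the topology of complete three-dimensional expanding gradient Ricci solitons $(M^3,g,f)$ with finitely generated fundamental group. Nothing is assumed about the curvature, the potential function or the behavior at infinity. We show that $M$ is the interior of a compact manifold and that, if orientable, it is diffeomorphic to a complete hyperbolic manifold. For an arbitrary fundamental group, the metric $e^{-2f}g$ is complete and negatively curved, so the universal cover is $\mathbb{R}^3$.

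With the known results on shrinking and steady solitons, this yields the list of all orientable three-manifolds with finitely generated fundamental group that carry a complete gradient Ricci soliton.
\end{abstract}

\maketitle

\section{Introduction}

A \textit{gradient Ricci soliton} is a Riemannian manifold $(M,g)$ with a smooth function $f$ such that
\begin{align}
\nabla df+Rc=\lambda g \label{sol}
\end{align}
for a constant $\lambda$. The cases $\lambda>0$, $\lambda=0$ and $\lambda<0$ are called shrinking, steady and expanding. Throughout, $M$ is connected, three-dimensional and without boundary. We allow $f$ to be constant.

Two of the three cases are governed by a sign on the curvature, since complete shrinking and steady solitons have nonnegative sectional curvature by B.-L. Chen \cite{Ch}. The shrinking ones are flat or are covered by the round $\mathbb{S}^3$ or $\mathbb{S}^2\times\mathbb{R}$; see \cite{Iv, CCZ}. For the geometry of the steady ones, see \cite{Br, La}.

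Expanding solitons obey no such sign condition. They include all complete hyperbolic manifolds, products of $\mathbb{R}$ with two-dimensional expanding solitons, the positively curved examples of Deruelle \cite{De}, and the cusped example of Ramos \cite{Ra} on $\mathbb{T}^2\times \mathbb{R}$. Their structure has been studied under additional hypotheses. Shin \cite{Sh} classified locally the three-dimensional gradient solitons with a double Ricci eigenvalue, extending a result of Catino, Mantegazza and Mazzieri \cite{CMM} on the steady case. Chen and Deruelle \cite{CD} studied the structure at infinity under curvature decay. Munteanu and Wang \cite{MW} proved that the scalar curvature bound $R\ge 2\lambda$ forces connectedness at infinity or a splitting. Chan, Ma and Zhang \cite{CMZ} and Cao and Xie \cite{CX} obtained a sign on the sectional curvature from positive scalar curvature and asymptotic conditions.

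Here we assume only completeness. We scale an expanding soliton so that $\lambda=-\frac12$. Then $R+|\nabla f|^2+f$ is constant, and we add a constant to $f$ so that
\begin{align}
F:=-f=R+\tfrac32+|\nabla f|^2. \label{norm}
\end{align}
We call such a soliton \textit{normalized}. Our starting point is that a sign on the curvature reappears after a conformal change.

\begin{thm}\label{thm1}
Let $(M^3,g,f)$ be a complete normalized expanding gradient Ricci soliton. Then $\hat g=e^{-2f}g$ is complete. Its sectional curvature on a plane $P$ with $g$-unit normal $\nu$ is
\begin{align}
\hat K(P)=-e^{2f}\Big(1+\frac R2+(\nu f)^2\Big)\le-\frac14e^{2f}<0. \label{hatK}
\end{align}
In particular, the universal cover of $M$ is diffeomorphic to $\mathbb{R}^3$.
\end{thm}

Thus neither $\mathbb{S}^2\times\mathbb{R}$ nor the Whitehead manifold carries a complete expanding gradient soliton. The metric $\hat g$ itself is familiar. It is the Einstein frame metric of the physics literature, and Z. Zhang \cite{ZZ} used it for shrinking solitons.

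The curvature of $\hat g$ tends to zero where $F\to\infty$. So the tameness theorem of Agol \cite{Ag} and Calegari--Gabai \cite{CG}, even in Bowditch's form for pinched negative curvature \cite{Bo}, does not apply to $\hat g$. Moreover, $F$ need not be proper, and we have no global bound on the curvature or the injectivity radius of $g$. The next theorem overcomes these difficulties by dividing $M$ into a part with pinched negative curvature and a part that is homotopically one-dimensional.

\begin{thm}\label{thm2}
For every $b\ge700$ there is $\Lambda=\Lambda(b)\geq 1$ with the following property. Every complete normalized expanding gradient Ricci soliton $(M^3,g,f)$ contains an open set $U$ with smooth boundary, $\{F\le b-1\}\subset U\subset\{F<b+1\}$, such that:

{\rm (i)} On each component of $U$, $g$ is conformal to a complete metric with sectional curvatures in $[-\Lambda,-\Lambda^{-1}]$.

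{\rm (ii)} $M\setminus U$ is homotopy equivalent, relative to $\partial U$, to a space obtained from $\partial U$ by attaching cells of dimension at most one.

In particular, $\pi_1(M)$ is the free product of a free group and the fundamental groups of the components of $U$.
\end{thm}

A three-manifold is \textit{tame} if it is diffeomorphic to the interior of a compact manifold with possibly empty boundary. The following is our main result.

\begin{thm}\label{thm3}
Let $(M^3,g,f)$ be a complete expanding gradient Ricci soliton with $\pi_1(M)$ finitely generated. Then $M$ is tame. If $M$ is orientable, it is diffeomorphic to a complete hyperbolic three-manifold.
\end{thm}

Since hyperbolic metrics solve (\ref{sol}), the second conclusion cannot be improved, and the first fails without finite generation. Applying the theorem to covers, we see that for any complete orientable expanding gradient soliton, every finitely generated subgroup of $\pi_1(M)$ is isomorphic to a Kleinian group. The dimension is essential: the four-dimensional expanding solitons of \cite{FIK} on line bundles over $\mathbb{CP}^1$ are not aspherical.

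\begin{thm}\label{thm4}
An orientable three-manifold with finitely generated fundamental group carries a complete gradient Ricci soliton if and only if it is diffeomorphic to one of the following:

{\rm (i)} a complete manifold of constant sectional curvature;

{\rm (ii)} $\mathbb{S}^2\times\mathbb{R}$ or its quotient by $(x,t)\mapsto(-x,-t)$.
\end{thm}

These are classifications up to diffeomorphism. We do not classify expanding solitons up to isometry.

\bigskip
The main point in Theorem \ref{thm2} is that, by the Hamilton--Ivey estimate, $F$ satisfies a two-convexity inequality above a universal level. We use this inequality in two ways. It lets the conformal factor blow up along a high level set while the curvature stays negative. It also excludes critical points of index two and three above that level, as in Sha's work on $p$-convex manifolds \cite{Sha}. As the level sets may be noncompact and collapsed, we first perturb $F$ to make one of them uniformly regular, following the chopping method of Cheeger and Gromov \cite{ChG}.

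\bigskip
Section 2 contains the curvature identities and the proof of Theorem \ref{thm1}. Sections 3 and 4 treat the regions below and above a high level of $F$. In Section 5 we study essential tori and prove Theorems \ref{thm2}--\ref{thm4}.

\section{Three-dimensional expanding gradient Ricci solitons}

Until the proof of Theorem \ref{thm4}, $(M^3,g,f)$ is a complete normalized expanding soliton. Unmarked norms and derivatives refer to $g$. For a plane $P\subset T_xM$ we write $\nu$ for a unit normal, $K(P)$ for the sectional curvature, $\tr_P$ for the trace over $P$, and $\nabla^Ph$ for the projection of $\nabla h$ to $P$. Put $S=R+\frac32$. Then (\ref{sol}) and (\ref{norm}) give
\begin{align}
\nabla dF=Rc+\tfrac12g,\qquad \Delta F=S,\qquad F=S+|\nabla F|^2. \label{basic}
\end{align}

We recall three known facts, none of which requires bounded curvature.

\begin{lemma}\label{known}
{\rm (i)} {\rm \cite{Zh}} The vector field $\nabla F$ is complete. Hence $g(t)=t\,\varphi_t^*g$, $t>0$, is a complete Ricci flow, where $\varphi_1=\mathrm{id}$ and $\partial_t\varphi_t=-t^{-1}\nabla F\circ\varphi_t$.

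{\rm (ii)} {\rm \cite{Ch, PRS}} $S\ge0$. Hence $0\le S\le F$ and $|\nabla F|^2\le F$.

{\rm (iii)} {\rm \cite[Corollary 1.5]{CXZ}} On a complete three-dimensional Ricci flow defined for $t\in[0,T]$, let $\mu$ be twice the least sectional curvature at a point. Then $R\ge|\mu|\big(\log(t|\mu|)-3\big)$ wherever $\mu<0$ and $t>0$.
\end{lemma}

In dimension three, $K(P)=\frac R2-Rc(\nu,\nu)$, so $\tr_PRc=\frac R2+K(P)$. Therefore
\begin{align}
\tr_P\nabla dF=K(P)+\tfrac14+\tfrac S2. \label{key}
\end{align}
The sectional curvature $K_w$ of a conformal metric $e^{2w}g$ is given by the standard formula
\begin{align}
e^{2w}K_w(P)=K(P)-\tr_P\nabla dw-(\nu w)^2. \label{conf}
\end{align}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Since $F\ge0$, we have $\hat g\ge g$, so $\hat g$ is complete. Take $w=F$ in (\ref{conf}) and use (\ref{key}). The term $K(P)$ cancels, leaving
\begin{align*}
e^{2F}\hat K(P)=-\tfrac14-\tfrac S2-(\nu F)^2.
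\end{align*}
This is (\ref{hatK}). The last assertion follows from the Cartan--Hadamard theorem.
\end{proof}

For a smooth function $h$, define the continuous function
\begin{align*}
Q(h)=\min_P\,\tr_P\nabla dh+\tfrac14|\nabla h|^2,
\end{align*}
where $P$ ranges over the planes at a given point.

\begin{lemma}\label{pinch}
For every plane $P$, we have $-\frac S4-75\le K(P)\le S+150$. Consequently $|Rm|+|\nabla dF|\le C(1+F)$ for a universal constant $C$, and
\begin{align}
Q(F)\ge\tfrac F4-75. \label{QF}
\end{align}
\end{lemma}
\begin{proof}
Apply Lemma \ref{known} (iii) to $g(t)$ on $[\tau,1]$ and let $\tau\to0$. We get $R\ge|\mu|(\log|\mu|-3)$ for the metric $g$ wherever $\mu<0$. If $\mu\le-e^5$, then $S\ge R\ge2|\mu|$, so $K(P)\ge-\frac S4$. Otherwise $K(P)>-\frac12e^5>-75$. The upper bound follows because the curvatures of three mutually orthogonal planes add up to $\frac R2$. Finally, (\ref{key}) gives $\tr_P\nabla dF\ge\frac S4-75$, and we add $\frac14|\nabla F|^2=\frac14(F-S)$.
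\end{proof}

\begin{lemma}\label{deriv}
For each $c>0$ and $k\ge0$, $|\nabla^kRm|$ and $|\nabla^kF|$ are bounded on $\{F\le c\}$ by a constant depending only on $c$ and $k$.
\end{lemma}
\begin{proof}
Since $|\nabla F|^2\le F$, the unit ball about a point of $\{F\le c\}$ lies in $\{F\le c'\}$, where $c'=(\sqrt c+1)^2$. We have
\begin{align*}
\partial_t\,(t\,F\circ\varphi_t)=(F-|\nabla F|^2)\circ\varphi_t\ge0.
\end{align*}
Thus $F\circ\varphi_t\le2F$ for $t\in[\frac12,1]$. By Lemma \ref{pinch}, the curvature of $g(t)$ is bounded on $\{F\le c'\}\times[\frac12,1]$ in terms of $c$. In particular the metrics $g(t)$ are uniformly equivalent there. Shi's local derivative estimates \cite{Shi} now bound $|\nabla^kRm|$ at $t=1$ on $\{F\le c\}$. The bounds for $F$ follow from (\ref{basic}).
\end{proof}

\section{The region where the potential is bounded}

Fix $b\ge700$. In this section, constants depend only on $b$ and on the order of differentiation. We first replace $F$ by a function for which $b$ is a regular value in a uniform sense.

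\begin{lemma}\label{transv}
There are a constant $\eta>0$ and a smooth function $G$ on $M$ such that:

{\rm (i)} $G=F$ where $|F-b|\ge1$, and $|\nabla^k(G-F)|\le\frac1b$ for $k=0,1,2$.

{\rm (ii)} $|G-b|+|\nabla G|\ge\eta$ on $M$.
\end{lemma}
\begin{proof}
We have no injectivity radius bound, so we work in tangent spaces. By Lemma \ref{deriv} there is $r>0$ such that, whenever $F(p)\le b+1$:
\begin{itemize}
\item $|F-F(p)|\le\frac14$ on $B(p,20r)$;
\item on the ball $B_{20r}\subset T_pM$, $\exp_p^*g$ lies between $\frac12$ and $2$ times the Euclidean metric;
\item all derivatives of $\exp_p^*g$ and $F\circ\exp_p$ are uniformly bounded on $B_{20r}$.
\end{itemize}

We start by constructing cutoff functions. Let $\kappa\ge0$ be a smooth radial function on $\mathbb{R}^3$ with integral one and support in $B_{r/4}$. For a $1$-Lipschitz function $h$ on $M$ and $F(x)<b+1$, put
\begin{align*}
h^*(x)=\int_{T_xM}h(\exp_xv)\,\kappa(v)\,dv.
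\end{align*}
Then $|h^*-h|\le\frac r4$. To differentiate $h^*$ at $p$, subtract the constant $h(p)$, lift by the local isometry $\exp_p$, and use the lift of $\exp_xv$ as the variable of integration. All derivatives then fall on a smooth kernel with uniform bounds. So $h^*$ is smooth and $|\nabla^kh^*|\le C_k$ for $k\ge1$.

Let $\{p_i\}$ be a maximal $r$-separated subset of $Z=\{|F-b|\le\frac12\}$. The balls $B(p_i,r)$ cover $Z$. Choose a smooth $\beta:\mathbb{R}\to[0,1]$ equal to $1$ on $(-\infty,2r]$ and to $0$ on $[3r,\infty)$. Define $\chi_i=\beta\big(d(p_i,\cdot)^*\big)$ on $B(p_i,5r)$ and $\chi_i=0$ elsewhere. Then $\chi_i=1$ on $B(p_i,\frac32r)$, the support of $\chi_i$ lies in $B(p_i,4r)\subset\{|F-b|<1\}$, and all derivatives of $\chi_i$ are uniformly bounded. Let $A\geq 1$ be a bound for $|\chi_i|+|\nabla\chi_i|+|\nabla d\chi_i|$.

By Bishop--Gromov comparison, the number of $p_j$ within distance $8r$ of a given $p_i$ is uniformly bounded. Hence the indices can be divided into classes $I_1,\dots,I_N$, with $N=N(b)$, so that the $\chi_i$ in each class have disjoint supports. We define
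\begin{align*}
G_0=F,\qquad G_k=G_{k-1}+\sum_{i\in I_k}t_i\chi_i\quad(1\le k\le N),
\end{align*}
for numbers $|t_i|\le1$ to be chosen. Whatever the choices, the functions $G_k\circ\exp_{p_i}$ belong to a fixed bounded subset $\mathcal K$ of $C^\infty(\overline B_r)$.

We claim that for each $\delta>0$ there is $\sigma>0$ such that every $h\in\mathcal K$ admits $t\in[-\delta,\delta]$ with
\begin{align*}
|h+t-b|+|dh|\ge\sigma\quad\text{on }\overline B_r.
\end{align*}
Otherwise there are $h_j\in\mathcal K$ for which this fails with $\sigma=1/j$, and a subsequence converges smoothly to some $h$. By Sard's theorem there is $t\in[-\delta,\delta]$ such that $|h+t-b|+|dh|>0$ on $\overline B_r$. The same $t$ works for $h_j$ when $j$ is large, a contradiction.

We now choose the $t_i$, together with constants $\eta_k>0$, by induction on $k$. Put
\begin{align*}
\delta_k=\frac1{2NA}\min\Big\{\frac1b,\eta_1,\dots,\eta_{k-1}\Big\}.
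\end{align*}
For $i\in I_k$ we have $G_k=G_{k-1}+t_i$ on $B(p_i,r)=\exp_{p_i}(B_r)$. By the claim there are $\eta_k>0$, depending only on $b$ and $\delta_k$, and $|t_i|\le\delta_k$ such that
\begin{align*}
|G_k-b|+|\nabla G_k|\ge\eta_k\quad\text{on }B(p_i,r),\quad i\in I_k.
\end{align*}
The later steps change the left-hand side by at most $\eta_k/2$ in total. Thus $G=G_N$ satisfies (i), and it satisfies (ii) on $Z$ with $\eta=\frac12\min_k\eta_k$. Outside $Z$ we have $|G-b|\ge\frac14$, so (ii) holds everywhere after decreasing $\eta$.
\end{proof}

Note that $G\ge0$. By (\ref{key}) and Lemma \ref{transv} (i),
\begin{align}
K(P)-\tr_P\nabla dG\le-\tfrac14+\tfrac2b\le-\tfrac18. \label{G1}
\end{align}
Also $Q(G)\ge Q(F)-\frac2b-\frac{\sqrt{b+1}}{2b}\ge Q(F)-1$. Where $G\ge b-2$ we have $F\ge697$, so (\ref{QF}) gives
\begin{align}
Q(G)\ge\tfrac F4-76\ge\tfrac F8>0\quad\text{on }\{G\ge b-2\}. \label{G2}
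\end{align}
We set
\begin{align*}
U=\{G<b\},\qquad \Sigma=\{G=b\},\qquad V=\{G\ge b\}.
\end{align*}
Then $\Sigma$ is a smooth surface, it is the common boundary of $U$ and $V$, and $\{F\le b-1\}\subset U\subset\{F<b+1\}$. Each of $U$, $\Sigma$ and $V$ may be unbounded, disconnected or empty.

\begin{lemma}\label{low}
There is a smooth function $w$ on $U$ such that $e^{2w}g$ is complete on each component of $U$ and $-\Lambda\le K_w\le-\Lambda^{-1}$ for a constant $\Lambda=\Lambda(b)$.
\end{lemma}
\begin{proof}
Let $\zeta$ be a smooth nondecreasing function with $\zeta=0$ on $(-\infty,b-2]$ and $\zeta=1$ on $[b-1,\infty)$. For $t<b$ put
\begin{align*}
\psi(t)=\int_{-\infty}^t\frac{\zeta(s)}{b-s}\,ds,\qquad\text{and let}\quad w=G+\psi(G)\ge0.
\end{align*}
Then $\psi'\ge0$ and $\psi''\ge\frac{\psi'}{b-t}\ge\frac14\psi'$, because $\psi'$ vanishes unless $b-t<2$. By (\ref{conf}),
\begin{align}
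e^{2w}K_w(P)=K(P)-(1+\psi')\tr_P\nabla dG-\psi''|\nabla^PG|^2-(1+\psi')^2(\nu G)^2. \label{Kw}
\end{align}
Both $\psi''$ and $(1+\psi')^2$ are at least $\frac14\psi'$. Hence (\ref{G1}) and (\ref{G2}) yield
\begin{align}
e^{2w}K_w(P)\le K(P)-\tr_P\nabla dG-\psi'\,Q(G)\le-\tfrac18\quad\text{on }U. \label{neg}
\end{align}

Let $\theta=b-G$. Where $0<\theta\le1$ we have $\psi(G)=c-\log\theta$ with $c=\psi(b-1)$. Multiplying (\ref{Kw}) by $\theta^2$, we get there
\begin{align*}
e^{2G+2c}K_w(P)&=\theta^2K(P)-(\theta^2+\theta)\tr_P\nabla dG-|\nabla^PG|^2-(1+\theta)^2(\nu G)^2\\
&=-|\nabla G|^2+O(\theta).
\end{align*}
The error term is uniform, since $K$, $G$, $\nabla G$ and $\nabla dG$ are bounded on $U$. By Lemma \ref{transv} (ii), $|\nabla G|\ge\eta-\theta$. So there is $\theta_0>0$ such that $K_w$ lies between two negative constants on $\{0<\theta\le\theta_0\}$. On $\{\theta\ge\theta_0\}$ the functions $w$, $\psi'(G)$ and $\psi''(G)$ are bounded, and the same conclusion follows from (\ref{Kw}) and (\ref{neg}).

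It remains to prove completeness. A path $\gamma:[0,1)\to U$ of finite length for $e^{2w}g$ has finite $g$-length, so it converges to a point of $\overline U$. Where $\theta\le1$ we have $|\nabla\log\theta|\le C\theta^{-1}\le Ce^w$. Hence $\log\theta$ is bounded below along $\gamma$, and the limit point lies in $U$.
\end{proof}

\begin{remark}
If the scalar curvature is bounded, take $b\ge\max\{700,\,2+\sup S\}$. Then $|\nabla F|\ge1$ on $\{F\ge b-1\}$, so we may take $G=F$, and the flow of $\nabla F/|\nabla F|^2$ shows that $M$ is diffeomorphic to $U$. In this case $M$ itself carries a complete metric of pinched negative curvature, whatever its fundamental group.
\end{remark}

\section{The region where the potential is large}

We keep $b$, $G$, $\Sigma$ and $V$ from Section 3. Since $G$ need not be proper, Morse theory cannot be applied to it directly. The linear growth of the lower bound in (\ref{G2}) leaves room to add a proper function.

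\begin{lemma}\label{morse}
There is a proper Morse function $H$ on $M$, bounded below, such that $\langle\nabla H,\nabla G\rangle>0$ on $\Sigma$ and every critical point of $H$ in $V$ has index at most one.
\end{lemma}
\begin{proof}
Consider the complete metric $g'=(1+F)g=e^{2v}g$, where $v=\frac12\log(1+F)$. By Lemmas \ref{known} and \ref{pinch}, $|\nabla v|$ and $|\nabla dv|$ are bounded and $|Rm|\le Ce^{2v}$. So $g'$ has bounded sectional curvature by (\ref{conf}).

A complete manifold of bounded sectional curvature carries a smooth proper function $\rho\ge0$ with bounded gradient and Hessian. This is a theorem of Shi; see \cite{Ta}. Take such a $\rho$ for $g'$. Since
\begin{align*}
\nabla d\rho=\nabla^{g'}d\rho+dv\otimes d\rho+d\rho\otimes dv-\langle\nabla v,\nabla\rho\rangle g,
\end{align*}
we have $|\nabla\rho|^2+|\nabla d\rho|\le C(1+F)$ in the metric $g$.

For $\epsilon>0$ the function $H=G+\epsilon\rho$ is proper and nonnegative. Using (\ref{G2}) and $|\nabla G|\le\sqrt F+1$, we find
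\begin{align*}
Q(H)\ge Q(G)-2\epsilon|\nabla d\rho|-\tfrac\epsilon2|\nabla G||\nabla\rho|\ge\tfrac F8-C\epsilon(1+F)\quad\text{on }V.
\end{align*}
On $\Sigma$ we have $|\nabla G|\ge\eta$, and $|\nabla\rho|$ is bounded. So for small $\epsilon$,
\begin{align*}
Q(H)>0\ \text{ on }V,\qquad\langle\nabla H,\nabla G\rangle>0\ \text{ on }\Sigma.
\end{align*}
These two conditions, properness and boundedness below are open in the strong Whitney $C^2$ topology, in which Morse functions are dense. We may therefore assume that $H$ is Morse. At a critical point in $V$, the inequality $Q(H)>0$ says that $\nabla dH$ has positive trace on every plane. So $\nabla dH$ has at most one negative eigenvalue there.
\end{proof}

\begin{lemma}\label{high}
$V$ is homotopy equivalent, relative to $\Sigma$, to a space obtained from $\Sigma$ by attaching cells of dimension at most one.
\end{lemma}
\begin{proof}
Put $X_c=\Sigma\cup\{x\in V:H(x)\le c\}$. Then $X_c=\Sigma$ for $c<\inf H$, and every compact subset of $V$ lies in some $X_c$. The field $-\nabla H$ is transverse to $\Sigma$ and points out of $V$. We follow its trajectories in $V$ and stop them when they reach $\Sigma$.

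Suppose that the compact set $V\cap H^{-1}[c,c']$ contains no critical point. Then every trajectory starting in $X_{c'}$ reaches $X_c$ in bounded time. The time of arrival is continuous, because the flow is transverse both to $\Sigma$ and to $\{H=c\}$. So $X_c$ is a strong deformation retract of $X_{c'}$.

The critical points in $V$ lie in its interior, and only finitely many lie below a given level. The proof of \cite[Theorem 3.2]{Mi} modifies the function only near the critical points and otherwise uses the deformation just described. It shows that, up to a deformation fixing $\Sigma$, passing a critical level attaches one $k$-cell for each critical point of index $k$. Passing to the union as in \cite[Theorem 3.5]{Mi}, we obtain a homotopy equivalence relative to $\Sigma$ between $V$ and $\Sigma$ with these cells attached. By Lemma \ref{morse}, $k\le1$.
\end{proof}

\section{Tameness and hyperbolization}

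By Theorem \ref{thm1}, $M$ is covered by $\mathbb{R}^3$. Hence it is aspherical and $\mathbb{P}^2$-irreducible; the latter means that every embedded sphere bounds a ball and there is no two-sided projective plane. We use three theorems on three-manifolds.

\begin{lemma}\label{top}
{\rm (i) (Bowditch \cite{Bo}, extending \cite{Ag, CG})} A complete orientable Riemannian three-manifold with finitely generated fundamental group is tame if its sectional curvatures lie between two negative constants.

{\rm (ii) (Tucker \cite{Tu})} A connected $\mathbb{P}^2$-irreducible three-manifold $X$ without boundary is tame if and only if, for every compact polyhedron $L\subset X$, each component of $X\setminus L$ has finitely generated fundamental group.

{\rm (iii) (Thurston \cite{Th}; see \cite{Ka})} Let $N$ be a compact orientable irreducible three-manifold with $\partial N\neq\emptyset$. Suppose that every $\pi_1$-injective map $\mathbb{T}^2\to N$ is homotopic into $\partial N$, and that $N$ is not the twisted interval bundle over the Klein bottle. Then the interior of $N$ has a complete hyperbolic metric.
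\end{lemma}

We check the hypotheses of (iii) by the classical method of displacement functions, which needs no pinching.

\begin{lemma}\label{tori}
{\rm (i)} Every $\pi_1$-injective map $\mathbb{T}^2\to M$ can be homotoped out of any given compact set.

{\rm (ii)} $M$ is not the orientable line bundle over the Klein bottle.
\end{lemma}
\begin{proof}
Let $\tilde M$ be the universal cover with the lift of $\hat g$, and let $\hat d$ be its distance. For $\gamma\in\pi_1(M)$, the function $d_\gamma(x)=\hat d(x,\gamma x)$ is convex, and it is positive if $\gamma\ne1$. Let $\alpha,\beta$ generate a subgroup isomorphic to $\mathbb{Z}^2$, and put $D=d_\alpha+d_\beta$.

We first show that $D$ has no minimum. Suppose that it has one at $p$, and let $\sigma$ be the geodesic segment from $p$ to $\alpha p$. Each of the convex functions $d_\alpha$ and $d_\beta$ takes equal values at the two ends of $\sigma$. Since their sum is minimal there, both are constant on $\sigma$. Let $\gamma$ be $\alpha$ or $\beta$. Since $\hat K<0$, the second variation formula shows that $\hat d(\sigma(t),\gamma\sigma(t))$ has positive second derivative unless both $\sigma$ and $\gamma\sigma$ are tangent to the connecting geodesic. So $\gamma$ preserves the complete geodesic containing $\sigma$. Then $\mathbb{Z}^2$ acts freely and properly discontinuously on a line, which is impossible.

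(i) Let $\alpha,\beta$ be the images of the standard generators of $\pi_1(\mathbb{T}^2)$, and choose $x_j$ with $D(x_j)\to\inf D$. We claim that the projections of the $x_j$ leave every compact subset of $M$. If not, then along a subsequence $\gamma_jx_j\to x$ for some $\gamma_j\in\pi_1(M)$. The elements $\gamma_j\alpha\gamma_j^{-1}$ and $\gamma_j\beta\gamma_j^{-1}$ move $x$ a bounded distance, so along a further subsequence they do not depend on $j$. For $j$ in this subsequence we get $D(\gamma_j^{-1}x)=\inf D$, a contradiction.

The geodesic quadrilateral with vertices $x_j,\alpha x_j,\alpha\beta x_j,\beta x_j$ lies in the closed ball of radius $D(x_j)$ about $x_j$. This ball is convex, so the quadrilateral bounds a disk in it. The disk projects to a map $\mathbb{T}^2\to M$, which is homotopic to the given map because $M$ is aspherical. Its image lies within bounded $\hat g$-distance of the projection of $x_j$. As $\hat g$ is complete, (i) follows.

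(ii) Suppose that $M$ is this bundle. Then $\pi_1(M)=\langle\alpha,\tau\mid\tau\alpha\tau^{-1}=\alpha^{-1}\rangle$. Take $\beta=\tau^2$. The double cover $M'=\tilde M/\langle\alpha,\beta\rangle$ is $\mathbb{T}^2\times\mathbb{R}$, and its deck involution exchanges the two sides of $\mathbb{T}^2\times\{0\}$. Since $\beta$ is central and $d_{\alpha^{-1}}=d_\alpha$, the function $D$ is invariant under $\pi_1(M)$. Let $m$ be its minimum on $\mathbb{T}^2\times\{0\}$, so that $m>\inf D$. The set $\{D<m\}\subset\tilde M$ is nonempty and convex. Its image in $M'$ is therefore connected, invariant under the involution, and disjoint from $\mathbb{T}^2\times\{0\}$. This is a contradiction.
\end{proof}

The remaining theorems now follow.

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Parts (i) and (ii) are Lemmas \ref{low} and \ref{high}. Write $\Gamma$ for the union of the cells in (ii). The homotopy equivalence is relative to $\Sigma$, so it extends by the identity to give
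\begin{align}
M\setminus L\simeq(\overline U\setminus L)\cup\Gamma \label{glue}
\end{align}
for every compact $L\subset U$, including $L=\emptyset$. Let $\mathcal G$ be the connected graph obtained from $\overline U\cup\Gamma$ by collapsing each component $\overline U_i$ of $\overline U$ to a vertex. By van Kampen's theorem,
\begin{align}
\pi_1(M)\cong\Big(\mathop{\ast}_i\pi_1(U_i)\Big)\ast\pi_1(\mathcal G), \label{free}
\end{align}
where the factors $\pi_1(U_i)$ are embedded by the inclusions. The group $\pi_1(\mathcal G)$ is free.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Suppose first that $M$ is orientable. Let $L\subset M$ be a compact polyhedron. Choose a compact connected set $L'$ containing $L$ and finitely many based loops that generate $\pi_1(M)$. Apply Theorem \ref{thm2} with $b\ge\max\{700,\,1+\max_{L'}F\}$, and let $U_0$ be the component of $U$ containing $L'$.

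The map $\pi_1(U_0)\to\pi_1(M)$ is onto. By (\ref{free}) it is an isomorphism, all other components of $U$ are simply connected, and $\mathcal G$ is a tree. In particular $\pi_1(U_0)$ is finitely generated. So $U_0$ is tame, by Theorem \ref{thm2} (i) and Lemma \ref{top} (i). It is also covered by $\mathbb{R}^3$, and Lemma \ref{top} (ii) shows that each component of $U_0\setminus L$ has finitely generated fundamental group.

Since $\mathcal G$ is a tree, $\overline U\cup\Gamma$ is obtained from $\overline U_0$ by attaching simply connected spaces, each at a single point of $\partial U_0$. These points are not in $L$. By (\ref{glue}), the components of $M\setminus L$ therefore have the same fundamental groups as those of $\overline U_0\setminus L$, and hence as those of its interior $U_0\setminus L$. Thus these groups are finitely generated. As $L$ was arbitrary, $M$ is tame by Lemma \ref{top} (ii).

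If $M$ is not orientable, its orientation cover is tame by the above. Each component of $M\setminus L$ is covered, with degree at most two, by a component of the complement of the preimage of $L$. So its fundamental group is finitely generated, and $M$ is again tame.

Now let $M$ be orientable, and write it as the interior of a compact manifold $N$. If $\partial N=\emptyset$, then $\Delta F=S\ge0$ forces $F$ to be constant, so $g$ is Einstein and hence has constant negative curvature. Suppose that $\partial N\ne\emptyset$. The manifold $N$ is irreducible. By Lemma \ref{tori} (i), every $\pi_1$-injective torus is homotopic into a collar of $\partial N$, and hence into $\partial N$. By Lemma \ref{tori} (ii), $N$ is not the twisted interval bundle over the Klein bottle. Lemma \ref{top} (iii) gives a complete hyperbolic metric on $M$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm4}]
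Metrics of constant curvature solve (\ref{sol}) with $f$ constant. The manifolds in (ii) carry the shrinking cylinder, with $\lambda=\frac12$ and $f=t^2/4$.

Conversely, let $(M,g,f)$ be a complete orientable gradient soliton with finitely generated fundamental group. If it is expanding, apply Theorem \ref{thm3}. If it is shrinking, then by \cite{Iv, CCZ} it has constant curvature or is a noncompact quotient of the round $\mathbb{S}^2\times\mathbb{R}$. The orientable noncompact quotients are those in (ii).

Let the soliton be steady. It has nonnegative sectional curvature by \cite{Ch}. If $M$ is closed, then $\int R=-\int\Delta f=0$, so $g$ is flat. Otherwise $M$ is diffeomorphic to the normal bundle of a soul \cite{CGl}. If the soul is a point, a circle, a torus or a Klein bottle, this bundle carries a complete flat metric. If the soul were $\mathbb{S}^2$ or $\mathbb{RP}^2$, the universal cover would have two ends and would split isometrically as the product of a two-sphere with $\mathbb{R}$. Tracing (\ref{sol}) over that sphere and integrating would show that its total Gauss curvature is zero, contrary to the Gauss--Bonnet theorem.
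\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} I. Agol, \textit{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem{Bo} B. H. Bowditch, \textit{Notes on tameness}, Enseign. Math. 56 (2010), 229--285.

\bibitem{Br} S. Brendle, \textit{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013), 731--764.

\bibitem{CG} D. Calegari and D. Gabai, \textit{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006), 385--446.

\bibitem{CCZ} H.-D. Cao, B.-L. Chen and X.-P. Zhu, \textit{Recent developments on Hamilton's Ricci flow}, Surv. Differ. Geom. 12 (2008), 47--112.

\bibitem{CX} H.-D. Cao and J. Xie, \textit{Curvature pinching of asymptotically conical gradient expanding Ricci solitons}, arXiv:2510.05075.

\bibitem{CMM} G. Catino, C. Mantegazza and L. Mazzieri, \textit{A note on Codazzi tensors}, Math. Ann. 362 (2015), 629--638.

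\bibitem{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, \textit{Hamilton--Ivey estimates for gradient Ricci solitons}, arXiv:2112.11025.

\bibitem{CGl} J. Cheeger and D. Gromoll, \textit{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem{ChG} J. Cheeger and M. Gromov, \textit{Chopping Riemannian manifolds}, in: Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52 (1991), 85--94.

\bibitem{Ch} B.-L. Chen, \textit{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009), 363--382.

\bibitem{CXZ} B.-L. Chen, G. Xu and Z. Zhang, \textit{Local pinching estimates in 3-dim Ricci flow}, Math. Res. Lett. 20 (2013), 845--855; arXiv:1206.1814.

\bibitem{CD} C.-W. Chen and A. Deruelle, \textit{Structure at infinity of expanding gradient Ricci soliton}, arXiv:1108.1468.

\bibitem{De} A. Deruelle, \textit{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016), 188--249.

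\bibitem{FIK} M. Feldman, T. Ilmanen and D. Knopf, \textit{Rotationally symmetric shrinking and expanding gradient K\"ahler--Ricci solitons}, J. Differential Geom. 65 (2003), 169--209.

\bibitem{Iv} T. Ivey, \textit{Ricci solitons on compact three-manifolds}, Differential Geom. Appl. 3 (1993), 301--307.

\bibitem{Ka} M. Kapovich, \textit{Hyperbolic Manifolds and Discrete Groups}, Progr. Math. 183, Birkh\"auser, 2001.

\bibitem{La} Y. Lai, \textit{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024), 297--328.

\bibitem{Mi} J. Milnor, \textit{Morse Theory}, Ann. of Math. Stud. 51, Princeton University Press, 1963.

\bibitem{MW} O. Munteanu and J. Wang, \textit{Analysis of weighted Laplacian and applications to Ricci solitons}, Comm. Anal. Geom. 20 (2012), 55--94.

\bibitem{PRS} S. Pigola, M. Rimoldi and A. G. Setti, \textit{Remarks on non-compact gradient Ricci solitons}, Math. Z. 268 (2011), 777--790.

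\bibitem{Ra} D. Ramos, \textit{An asymptotically cusped three dimensional expanding gradient Ricci soliton}, arXiv:1211.4513.

\bibitem{Sha} J.-P. Sha, \textit{$p$-convex Riemannian manifolds}, Invent. Math. 83 (1986), 437--447.

\bibitem{Shi} W.-X. Shi, \textit{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989), 223--301.

\bibitem{Sh} J. Shin, \textit{Three-dimensional Ricci-degenerate Riemannian manifolds satisfying geometric equations}, arXiv preprint, January 2018.

\bibitem{Ta} L.-F. Tam, \textit{Exhaustion functions on complete manifolds}, in: Recent Advances in Geometric Analysis, Adv. Lect. Math. 11, International Press, 2010, 211--215.

\bibitem{Th} W. P. Thurston, \textit{Three dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982), 357--381.

\bibitem{Tu} T. W. Tucker, \textit{Non-compact 3-manifolds and the missing-boundary problem}, Topology 13 (1974), 267--273.

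\bibitem{ZZ} Z. Zhang, \textit{Degeneration of shrinking Ricci solitons}, Int. Math. Res. Not. (2010), 4137--4158.

\bibitem{Zh} Z.-H. Zhang, \textit{On the completeness of gradient Ricci solitons}, Proc. Amer. Math. Soc. 137 (2009), 2755--2759.

\end{thebibliography}

\end{document}
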